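\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Smooth standing waves and motion by curvature in spatially periodic bistable reaction-diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Under the parabolic scaling, the interfaces of a balanced bistable equation move by curvature. Barles and Souganidis extended this law to periodic media, assuming that there are pulsating standing waves which depend smoothly on their phase and direction. Later work showed that this assumption typically fails and that interfaces may be pinned. It has remained unclear whether the assumption, or the law, holds for any truly two-dimensional periodic potential. We show that both do. Near any homogeneous double-well potential, we construct an infinite-dimensional family of periodic potentials in the plane with smooth standing waves in all directions, rational ones included, and we determine exactly which first-order perturbations can occur. Thus Hopf's rigidity theorem for two-tori has no analogue for diffuse interfaces. We also prove that in these media interfaces converge, globally in time, to a curvature flow with smooth positive coefficients. The construction extends to all rational directions at once an idea of Ding and Giletti, who used the reaction term to act separately on finitely many directions.
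\end{abstract}

\section{Introduction}

This paper is about the equation
\begin{equation}\label{main}
\partial_t u=\Delta u+f(x,u),\quad x\in\R^2,\qquad f(x,u)=f_0(u)+\partial_uV(x,u),
\end{equation}
where $f_0$ is a balanced bistable nonlinearity and $V$ is periodic in $x$. We write $\T^2=\R^2/(2\pi\Z)^2$ and, for $\theta\in\Sp^1$,
$$e=(\cos\theta,\sin\theta),\qquad \tau=(-\sin\theta,\cos\theta).$$
Our standing assumptions are the following.

\begin{defi}
A function $f_0\in C^\infty(\R)$ is \textbf{balanced bistable} if it vanishes at $0$ and $1$ with negative derivative, and $P_0(u):=-\int_0^uf_0$ is positive in $(0,1)$ and vanishes at $1$. We fix such an $f_0$ and a compact interval $J\subset(0,1)$ with nonempty interior. We denote by $\cV$ the space of smooth real functions $V$ on $\T^2\times\R$ supported in $\T^2\times J$.
\end{defi}

Thus \eqref{main} is the gradient flow of $\int\frac12|\nabla u|^2+P_0(u)-V(x,u)$, and the wells $0$ and $1$ have the same energy. Let $U_0$ be a decreasing solution of $U_0''+f_0(U_0)=0$ with $U_0(-\infty)=1$ and $U_0(+\infty)=0$. Let $\cS$ be the space of smooth functions on $\Sp^1\times\R\times\T^2$ which decay rapidly, together with all their derivatives.

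\begin{defi}\label{def:wave}
A \textbf{smooth family of pulsating standing waves} is a function $\Phi(\theta,s,x)$ with $\Phi-U_0(s)\in\cS$ and $\partial_s\Phi<0$, such that
$$x\mapsto\Phi(\theta,x\cdot e-t,x)$$
is a steady state of \eqref{main} for every $\theta\in\Sp^1$ and $t\in\R$.
\end{defi}

For each direction, the graphs of these steady states foliate $\R^2\times(0,1)$. When $V=0$ one takes $\Phi=U_0$, and interfaces move by curvature on large scales \cite{ess}. For equations with periodic coefficients, Barles and Souganidis \cite{bs} derived an anisotropic curvature flow. Their result is conditional: it assumes a smooth family of pulsating standing waves, together with further correctors.

What is known about this assumption is mostly negative. Plane-like minimizers exist in every direction \cite{moser1,val}, but they may leave gaps \cite{bangert}. Morfe \cite{morfe1} showed that pulsating standing waves can be discontinuous, and proved the sharp interface limit for graphs in laminar media, that is, media which are invariant in some direction. Feldman and Morfe \cite{fm} showed that gaps are generic, and constructed media where interfaces are pinned in every direction. The limit is known when only the coefficient of $\partial_tu$ oscillates \cite{morfe2}, but then the energy and its standing waves are homogeneous. To our knowledge, neither smooth families nor a nontrivial curvature flow have been obtained for any non-laminar periodic energy, other than a homogeneous one written in new variables.

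There is also a reason to suspect that no example exists. The sharp interface counterparts of standing waves in the plane are geodesics. By a theorem of Hopf \cite{hopf}, a periodic Riemannian metric on $\R^2$ whose geodesics are all minimizing must be flat.

\subsection{Smooth standing waves and main results}

Our first result shows that diffuse interfaces are not rigid in this way.

\begin{theo}\label{th1}
Let $V_1\in\cV$ satisfy
\begin{equation}\label{cond}
\int_{\T^2}\int_\R V_1(x,U_0(s))\,e^{-ik\cdot x+i|k|s}\,ds\,dx=0\quad\hbox{for all }k\in\Z^2\setminus\{0\}.
\end{equation}
Then for every small $\eta>0$ there is $V_\eta\in\cV$ such that \eqref{main} with $V=V_\eta$ has a smooth family of pulsating standing waves $\Phi_\eta$, and
$$V_\eta=\eta V_1+O(\eta^{4/3})\ \hbox{ in }C^\infty,\qquad \Phi_\eta-U_0=O(\eta)\ \hbox{ in }\cS.$$
Conversely, let $V_1\in\cV$. If such families exist with $V_\eta=\eta V_1+o(\eta)$ and $\Phi_\eta-U_0=O(\eta)$, then \eqref{cond} holds.
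\end{theo}

Condition \eqref{cond} leaves a lot of room. It holds whenever
$$V_1(x,U_0(s))=(\partial_s^2-\Delta_x)g(x,s)$$
with $g$ smooth and supported in $\T^2\times U_0^{-1}(J)$. In particular $V_1$, and hence $V_\eta$, may have nonzero Fourier modes in two independent directions. Such a medium is not laminar.

The starting point of the proof is an idea of Ding and Giletti \cite{dg}. To prescribe the speeds of pulsating waves in finitely many rational directions $\zeta$, they perturb $f_0$ by terms arranged along the graphs of the translates of $U_0(x\cdot\zeta)$. The dependence on $u$ gives them a separate control for each direction, and a degree argument then selects the controls. Here every rational direction produces an obstruction. We remove all of these together, with a sum of terms each of which oscillates across the graphs of the waves in one rational direction. These graphs are now curved and unknown, so the degree argument is replaced by a Newton scheme.

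Other ingredients are also borrowed. Solving the linearized equation with the help of the Jacobi fields of an approximate solution is the method of Moser \cite{moser2} and Levi and Moser \cite{lm}, who treat one Diophantine direction. The correction of a first-order deformation by inverting a Radon transform within a Nash--Moser scheme goes back to Guillemin's construction of Zoll surfaces \cite{gui}; see also \cite{amn}. Corsi and Kaloshin \cite{ck} cancel a whole cone of resonances for geodesic flows on $\T^2$.

\subsection{The sharp interface limit}

Given a family $\Phi$, define the surface tension and the friction coefficient by
\begin{align*}
\sigma(\theta)&=\frac1{4\pi^2}\int_{\T^2}\int_\R\Big(\frac12|(e\partial_s+\nabla_x)\Phi|^2+P_0(\Phi)-V(x,\Phi)\Big)\,ds\,dx,\\
m(\theta)&=\frac1{4\pi^2}\int_{\T^2}\int_\R|\partial_s\Phi|^2\,ds\,dx,
\end{align*}
and set $\mu=(\sigma+\sigma'')/m$. We consider the motion $\nu=-\mu(\theta)\kappa$ of the boundary of a set. Here $e$ is the outward normal, $\nu$ is the normal velocity, and $\kappa$ is the curvature, positive for a disc. The level set form of this motion is
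\begin{equation}\label{levelset}
\partial_t\phi=\mu\Big(-\frac{\nabla\phi}{|\nabla\phi|}\Big)\,|\nabla\phi|\,{\rm div}\frac{\nabla\phi}{|\nabla\phi|}.
\end{equation}

\begin{theo}\label{th2}
Let $V=V_\eta$ and $\Phi=\Phi_\eta$ be given by Theorem~\ref{th1}, with $\eta$ small. Then $\mu$ is smooth and positive. Let $A_0\subset\R^2$ be bounded and open, and let $u^\eps$ solve
\begin{equation}\label{scaled}
\partial_tu^\eps=\Delta u^\eps+\eps^{-2}f(x/\eps,u^\eps),\qquad u^\eps(0,\cdot)=\mathbf 1_{A_0}.
\end{equation}
Let $\phi$ be the viscosity solution of \eqref{levelset} whose initial datum is continuous, positive exactly in $A_0$, negative exactly outside $\overline{A_0}$, and constant outside a ball. Then, as $\eps\to0$,
$$u^\eps\to1\ \hbox{ locally uniformly in }\{\phi>0\},\qquad u^\eps\to0\ \hbox{ locally uniformly in }\{\phi<0\}.$$
\end{theo}

This is the type of limit predicted in \cite{bs}, and the formula for $\mu$ is the Einstein relation of \cite{morfe1}. The second correctors assumed in \cite{bs} are not available to us in rational directions. We avoid them by adjusting the curvature of the test curves near those directions. A similar difficulty is treated in \cite{morfe2}.

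Our results have two limitations. They concern the plane only, because Lemma~\ref{division} is two-dimensional. They also use a general dependence of the potential on $(x,u)$, as in \cite{dg}. We do not decide whether examples exist in the other classes studied in \cite{bs,morfe1,fm}, where the potential is a function of $u$ alone, or the product of such a function with a function of $x$.

\section{Preliminaries: Properties of approximate standing waves}

It is convenient to work with
$$U(\theta,r,X):=\Phi(\theta,r,X+re)=U_0(r)+v(\theta,r,X),\qquad v\in\cS.$$
We write $\partial_e=e\cdot\nabla_X$ and $\partial_\tau=\tau\cdot\nabla_X$, and \emph{a dot always denotes $\partial_\tau$}. With $y=(v,V)$, the equation in Definition~\ref{def:wave} becomes $E(y)=0$, where
$$E(y):=\partial_r^2U+\ddot U+f(X+re,U).$$
The derivative of $E$ in the direction $(w,W)$ is $Lw+W_u$, where
$$L=\partial_r^2+\partial_\tau^2+\partial_uf(X+re,U),\qquad W_u:=\partial_uW(X+re,U).$$
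We set $\ip pq=\int_\R pq\,dr$, which is a function of $(\theta,X)$. For a function $g(\theta,X)$, we denote by $\hat g_k(\theta)$ its Fourier coefficients in $X$, and by $\bar g=\hat g_0$ its mean. For $k\ne0$, the angle $\theta_k$ is defined by $e(\theta_k)=k/|k|$.

\subsection{Norms and tame maps}

On $\cS$ we use the norms
$$\|v\|_n=\sum_{|\alpha|\le n}\|Z^\alpha v\|_{L^2},\qquad Z^\alpha=r^{\alpha_1}\partial_r^{\alpha_2}\partial_{X_1}^{\alpha_3}\partial_{X_2}^{\alpha_4}\partial_\theta^{\alpha_5}.$$
They are equivalent to the norms given by the powers of $1+r^2-\partial_r^2-\Delta_X-\partial_\theta^2$. On $\cV$ and on $C^\infty(\Sp^1\times\T^2)$, $\|\cdot\|_n$ is the $H^n$ norm. All these norms satisfy the usual interpolation inequalities in $n$.

As in \cite{ham}, a map is \emph{tame} if there is $d$ such that
$$\|\hbox{output}\|_n\le C_n(1+\|\hbox{input}\|_{n+d})\quad\hbox{for all }n,$$
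whenever $\|\hbox{input}\|_d$ is small. If a map of $(y,F)$ is tame and linear in $F$, homogeneity improves this bound to $C_n(\|F\|_{n+d}+\|y\|_{n+d}\|F\|_d)$. Compositions of tame maps are tame. So are derivatives, multiplication by $r$, products, substitution in smooth functions, and inversion of maps close to a fixed diffeomorphism; see \cite[Part II]{ham}. The weight in $r$ is harmless here, since $W(X+re,U)$ is supported in a fixed range of $r$ when $W\in\cV$ and $v$ is small. In particular $E$ is tame.

The phrase ``$y$ is small'' means that $\|y\|_d\le\delta_0$ for suitable fixed $d$ and $\delta_0$. In Sections 2--4, constants do not depend on such $y$.

\subsection{Division by the tangential derivative}

Let $\mathcal R$ be the range of $\partial_\tau$ on the real space $C^\infty(\Sp^1\times\T^2)$. All small divisors are handled by the next lemma. It needs no arithmetic condition, because $\theta$ is a variable.

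\begin{lem}\label{division}
A smooth real function $g$ belongs to $\mathcal R$ if and only if $\bar g\equiv0$ and $\hat g_k(\theta_k)=0$ for all $k\neq0$. In that case there is a unique smooth $G$ with $\dot G=g$ and $\bar G\equiv0$, and $\|G\|_n\le C_n\|g\|_{n+1}$.
\end{lem}

\begin{proof}
The equation reads $i|k|\sin(\theta_k-\theta)\,\hat G_k=\hat g_k$. This gives the necessity and the uniqueness. Conversely, $\hat g_k$ vanishes at $\theta_k$. It also vanishes at $\theta_k+\pi=\theta_{-k}$, since it is the conjugate of $\hat g_{-k}$. By Hardy's inequality,
$$\|\hat G_k\|_{H^l(\Sp^1)}\le C_l|k|^{-1}\|\hat g_k\|_{H^{l+1}(\Sp^1)}.$$
It remains to square, multiply by $|k|^{2(n-l)}$, and sum over $k$ and $l\le n$.
\end{proof}

\subsection{Translations and rotations}

Translations and rotations of the interface are generated by
$$T=\partial_e-\partial_r,\qquad \Omega=\partial_\theta-r\partial_\tau.$$
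We define
\begin{gather*}
h=TU,\qquad j=\Omega U,\qquad \omega=\ip hh-\ip{\dot j}h+\ip j{\dot h},\\
\mathfrak e=\tfrac12(\partial_rU)^2+\tfrac12\dot U^2+P_0(U)-V(X+re,U),\qquad \cE=\int_\R\mathfrak e\,dr.
\end{gather*}
The functions $h$, $j$ and $\mathfrak e$ belong to $\cS$, and $h$ corresponds to $-\partial_s\Phi$. At $y=0$ we have $h=h_0:=-U_0'$, $j=0$ and $\omega=\ip{h_0}{h_0}>0$. For a function $c(\theta,X)$ we also set
$$Nc=c\,(h-2\dot j)-\dot c\,j.$$

\begin{lem}\label{identities}
For every $y$ and every smooth function $a(\theta,X)$, with $E=E(y)$,
\begin{gather}
Lh=TE,\qquad Lj=2\dot h+\Omega E,\qquad \Omega h=Tj,\label{jacobi}\\
\dot\omega=\ip{TE}j-\ip{\Omega E}h,\label{omega}\\
L(ah-\dot aj)=N\ddot a+a\,TE-\dot a\,\Omega E,\label{ansatz}\\
Eh=\partial_r(h\,\partial_rU)+\partial_\tau(h\dot U)-T\mathfrak e,\qquad \ip Eh=\partial_\tau\ip{\dot U}h-\partial_e\cE.\label{energy}
\end{gather}
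\end{lem}

\begin{proof}
Both $T$ and $\Omega$ annihilate $X+re$, and $T$ commutes with $\partial_r$ and $\partial_\tau$. Since $\partial_\theta e=\tau$ and $\partial_\theta\tau=-e$,
\begin{equation}\label{comm}
[\Omega,\partial_r]=\partial_\tau,\qquad[\Omega,\partial_\tau]=-\partial_e,\qquad[\Omega,\partial_e]=\partial_\tau.
\end{equation}
Hence $[\Omega,T]=0$ and $[\Omega,\partial_r^2+\partial_\tau^2]=-2\partial_\tau T$. Applying $T$ and $\Omega$ to $E$ gives \eqref{jacobi}. Next, for $p,q\in\cS$,
\begin{equation}\label{green}
\ip{Lp}q-\ip p{Lq}=\partial_\tau\big(\ip{\dot p}q-\ip p{\dot q}\big).
\end{equation}
With $(p,q)=(j,h)$ this is \eqref{omega}. Formula \eqref{ansatz} follows from \eqref{jacobi} and $L(ap)=aLp+2\dot a\dot p+\ddot ap$. Finally, \eqref{energy} is obtained by expanding $T\mathfrak e$ and then integrating in $r$.
\end{proof}

\subsection{A coercive operator}

The operator $L$ is not invertible, but it becomes so after a modification. We set
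$$Mz=Lz+Nc(z),\qquad c(z):=-\ip z{h_0}.$$

\begin{lem}\label{coercive}
If $y$ is small, then $M:\cS\to\cS$ is bijective, and $(y,F)\mapsto M^{-1}F$ is tame. Moreover, if $Mz=F$ and $c=c(z)$, then
\begin{equation}\label{reduced}
\omega c=\ip Fh+\partial_\tau\ip Fj-\ddot B-\ip z{TE}-\partial_\tau\ip z{\Omega E},
\end{equation}
where $B=\ip{\dot z}j-\ip z{\dot j}+\ip zh-c\ip jj$.
\end{lem}

\begin{proof}
{\it Step 1: Coercivity.} The operator $L_0=\partial_r^2+f_0'(U_0)$ on $L^2(\R)$ is nonpositive, and $0$ is an isolated simple eigenvalue with eigenfunction $h_0$. At $y=0$ we have $Mz=\ddot z+L_0z-\ip z{h_0}h_0$. Therefore
$$-\int z\,Mz\ge C^{-1}|z|_0^2,\qquad |z|_0:=\|z\|_0+\|\partial_rz\|_0+\|\dot z\|_0.$$
This persists for small $y$, since the additional terms involve only $z$ and $\dot z$, with small coefficients. In particular $M$ is injective.

For $\delta>0$, the operator $M_\delta=M+\delta(\partial_\theta^2+\Delta_X)$ is uniformly elliptic and coercive. By the Lax--Milgram theorem and standard weighted elliptic estimates, $M_\delta z=F\in\cS$ has a solution $z\in\cS$. Also $|p|_0\le C\|M_\delta p\|_0$ for all $p\in\cS$, uniformly in $\delta$.

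{\it Step 2: Higher norms.} Let $|z|_n=\sum_{|\alpha|\le n}|Z^\alpha z|_0$. We apply the last inequality to $p=Z^\alpha z$ with $|\alpha|=n$. The term in $\delta$ commutes with $Z^\alpha$, and $[M,Z^\alpha]z$ consists of two kinds of terms.

In the first kind, a factor of $Z^\alpha$ is spent on a coefficient, on $h_0$, or on a commutator between $r$ and $\partial_r$. These terms are bounded in $L^2$ by
$$C_n\sum_{l=1}^n(1+\|y\|_{l+d})\,|z|_{n-l},$$
with $d$ fixed. In the second kind, factors $\partial_\theta$ fall on the vector $\tau$ in $\partial_\tau^2z$ or in $\partial_\tau c(z)$. If one factor does so in $\partial_\tau^2z$, it produces $-2\partial_\tau\partial_e$. In all other cases the result is a derivative of $z$, or of $c(z)$, of order at most $n$. So these terms are bounded by sums of $C_n|Z^\beta z|_0$ with $|\beta|\le n$ and $\beta_5<\alpha_5$.

Induction on $\alpha_5$ absorbs the second kind. Induction on $n$ and interpolation then give
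$$|z|_n\le C_n\sum_{l=0}^n(1+\|y\|_{l+d})\|F\|_{n-l}\le C_n'\big(\|F\|_n+\|y\|_{n+d}\|F\|_0\big).$$
These bounds are uniform in $\delta$, and we let $\delta\to0$.

{\it Step 3: The identity.} Put $B_1=\ip{\dot z}h-\ip z{\dot h}-c\ip jh$. We have
$$\ip{Nc}h=\omega c-\partial_\tau\big(c\ip jh\big),\qquad \ip{Nc}j=c\ip hj-\partial_\tau\big(c\ip jj\big).$$
Together with \eqref{jacobi} and \eqref{green}, this gives
$$\ip Fh=\omega c+\dot B_1+\ip z{TE},\qquad \ip Fj=-B_1+\dot B+\ip z{\Omega E}.$$
Eliminating $B_1$ yields \eqref{reduced}.
\end{proof}

\section{Removing the resonances}

In this section $y$ is small. By Lemma~\ref{division} and \eqref{energy}, the obstructions to solving the linearized equation are the numbers $\hat\cE_k(\theta_k)$. We first show that a change of the potential can cancel all of them. We then show that there is no other obstruction, up to a quadratic error.

\subsection{Construction of the perturbation}

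For $W\in\cV$ let
$$\cI W(\theta,X)=\int_\R W(X+re,U)\,dr,\qquad\hbox{so that}\qquad \ip{W_u}h=\partial_e\,\cI W.$$
Fix a smooth function $\chi\ge0$, supported in the interior of $J$, with $\int_\R\chi(U_0(s))\,ds=1$. For sequences $b=(b_k)_{k\in\Z^2\setminus\{0\}}$ we use the norms $\|b\|_n=\sum|k|^n|b_k|$.

\begin{prop}\label{control}
For every rapidly decreasing complex sequence $b$, there is $W\in\cV$ supported in $\T^2\times{\rm supp}\,\chi$ such that
$$\widehat{(\cI W)}_k(\theta_k)=b_k\quad\hbox{for all }k\neq0.$$
The map $(y,b)\mapsto W$ is tame, and real-linear in $b$.
\end{prop}

\begin{proof}
{\it Step 1: The ansatz.} For $u\in J$, the equation $\Phi(\theta,s,x)=u$ has a unique solution $s=S(\theta,x,u)$. Write $S=S_0(u)+S_1$, where $S_0=U_0^{-1}$. Then $\|S_1\|_{C^n}\le C_n\|v\|_{n+d}$. Define
$$\varphi_k(x,u)=k\cdot x-|k|\,S(\theta_k,x,u).$$
The level sets of $\varphi_k$ are the graphs of the approximate waves in direction $k/|k|$. The changes of variables $x=X+re$ and $r=S$ give
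$$\widehat{(\cI W)}_k(\theta_k)=\frac1{4\pi^2}\iint W\,e^{-i\varphi_k}\,|\partial_uS(\theta_k,x,u)|\,du\,dx.$$
We look for $W$ in the form
\begin{equation}\label{W}
W(x,u)=\chi(u)\sum_{l\ne0}\big(\gamma_l\,e^{i\varphi_l(x,u)}+\overline{\gamma_l}\,e^{-i\varphi_l(x,u)}\big).
\end{equation}
The equations to be solved are then $\mathcal A\gamma=b$, where
$$(\mathcal A\gamma)_k=\sum_l\big(A^+_{kl}\gamma_l+A^-_{kl}\overline{\gamma_l}\big),\qquad
A^\pm_{kl}=\frac1{4\pi^2}\iint\chi\,|\partial_uS(\theta_k,\cdot)|\,e^{i(\pm\varphi_l-\varphi_k)}.$$
When $S_1=0$, this operator is
$$(\mathcal A_0\gamma)_k=\gamma_k+\beta_k\overline{\gamma_{-k}},\qquad \beta_k=\int_\R\chi(U_0(s))\,e^{2i|k|s}\,ds.$$
Each $|\beta_k|$ is less than $1$, and $\beta_k\to0$ as $|k|\to\infty$. So $\mathcal A_0$ is invertible for every norm $\|\cdot\|_n$, with a bound independent of $n$.

{\it Step 2: Different controls interact weakly.} We claim that, for all $n\ge0$,
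\begin{equation}\label{decay}
|A^\pm_{kl}-(A_0)^\pm_{kl}|\le C_n(1+|k-l|)^{-n}\,\|S_1\|_{C^{n+3}}.
\end{equation}
Replace $S$ by $S_0+tS_1$, $t\in[0,1]$. It is enough to prove the same bound for $\partial_tA^\pm_{kl}$.

For $A^+$, the case $k=l$ is immediate. Let $\lambda=|k-l|\ge1$. The phase is
$$(l-k)\cdot x-(|l|-|k|)S_0(u)-tH,\qquad H=|l|S_1(\theta_l,\cdot)-|k|S_1(\theta_k,\cdot).$$
The map $k\mapsto|k|S_1(\theta_k,\cdot)$ extends to a positively $1$-homogeneous map on $\R^2$, so
$$\|H\|_{C^p}\le C\lambda\|S_1\|_{C^{p+1}}\quad\hbox{for all }p.$$
Thus the $x$-gradient of the phase has length at least $\lambda/2$, and its $C^p$ norm is at most $C_p\lambda(1+\|S_1\|_{C^{p+2}})$. The amplitude in $\partial_tA^+_{kl}$ has $C^p$ norm at most $C_p\lambda\|S_1\|_{C^{p+1}}$. After $n+1$ integrations by parts in $x$, we obtain $\lambda^{-n}$ times a sum of terms bounded by
$$C_n\|S_1\|_{C^{p_0+1}}\prod_{i\ge1}\big(1+\|S_1\|_{C^{p_i+2}}\big),\qquad \sum_{i\ge0}p_i\le n+1.$$
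By interpolation, each of these is at most $C_n\|S_1\|_{C^{n+3}}$.

For $A^-$, take $\lambda=|k|+|l|$. The $u$-derivative of the phase has modulus at least $\lambda/C$, and the same argument applies with integrations by parts in $u$. Since $1+|k-l|\le2\lambda$, \eqref{decay} follows.

{\it Step 3: Inversion.} We have $|k|^n\le2|l|^n+C_n|k-l|^n$, and $\sum_{k\in\Z^2}(1+|k|)^{-3}<\infty$. Hence \eqref{decay} gives
$$\|(\mathcal A-\mathcal A_0)\gamma\|_n\le C\|S_1\|_{C^6}\|\gamma\|_n+C_n\|S_1\|_{C^{n+6}}\|\gamma\|_0,$$
where $C$ does not depend on $n$. For small $y$, the Neumann series for $\gamma=\mathcal A^{-1}b$ therefore converges in every norm, and
$$\|\gamma\|_n\le C\|b\|_n+C_n\|S_1\|_{C^{n+6}}\|b\|_0.$$
Finally, the chain rule and interpolation give $\|e^{i\varphi_l}\|_{C^n}\le C_n(|l|^n+|l|\,\|S_1\|_{C^n})$. So the series \eqref{W} converges in $C^\infty$ and depends tamely on $(y,b)$.
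\end{proof}

\subsection{The linearized equation}

The linearized equation is of second order along the interface. We must therefore divide twice by $\partial_\tau$, although Proposition~\ref{control} provides only one condition for each resonance. The second division is made possible by the variational structure.

\begin{prop}\label{linear}
Let $F=\alpha E+W_u$, with $\alpha\in\R$ and $W\in\cV$. Assume that $\widehat{\ip Fh}_k(\theta_k)=0$ for all $k\neq0$. Then there is $w\in\cS$, depending linearly on $F$ and tamely on $(y,F)$, such that for some fixed $d$,
$$\|Lw-F\|_0\le C\|E\|_d\,\|F\|_d.$$
\end{prop}

\begin{proof}
{\it Step 1: Two divisions.} By \eqref{energy} and $\ip{W_u}h=\partial_e\cI W$, the function $\ip Fh$ has zero mean. Lemma~\ref{division} gives $G_1$ with $\dot G_1=\ip Fh$.

Integrate $\Omega(Fh)-T(Fj)$ in $r$ and use $\Omega h=Tj$. We find
$$\partial_\theta\ip Fh-\partial_e\ip Fj=\partial_\tau\ip{rF}h+\ip{\Omega F}h-\ip{TF}j.$$
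For $W_u$ the last two terms cancel, because $\Omega W_u=j\,\partial_u^2W$ and $TW_u=h\,\partial_u^2W$. For $E$ they add up to $-\dot\omega$, by \eqref{omega}. So the right-hand side belongs to $\mathcal R$. Since $\partial_\theta\dot G_1=\partial_\tau\partial_\theta G_1-\partial_eG_1$, we conclude that
$$\partial_e\big(G_1+\ip Fj\big)\in\mathcal R.$$
At $\theta=\theta_k$, the operator $\partial_e$ multiplies the $k$-th Fourier coefficient by $i|k|\neq0$. Hence Lemma~\ref{division} applies to $G_1+\ip Fj$ minus its mean. It provides $G_2$ with
$$\ddot G_2=\ip Fh+\partial_\tau\ip Fj.$$

{\it Step 2: The approximate solution.} Let $z=M^{-1}F$, and let $c$ and $B$ be as in Lemma~\ref{coercive}. The function $\bar\omega(\theta)$ is close to $\ip{h_0}{h_0}$, so we may define
$$a=(G_2-B)/\bar\omega,\qquad w=z+ah-\dot aj.$$
All these operations are tame, and linear in $F$. By \eqref{ansatz} and \eqref{reduced},
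\begin{gather*}
Lw-F=N(\ddot a-c)+a\,TE-\dot a\,\Omega E,\\
\bar\omega\,(\ddot a-c)=(\omega-\bar\omega)\,c+\ip z{TE}+\partial_\tau\ip z{\Omega E}.
\end{gather*}
By \eqref{omega} and Lemma~\ref{division}, $\omega-\bar\omega$ is bounded in any fixed norm by a fixed norm of $E$. Thus every term in $Lw-F$ is the product of a factor controlled by $E$ and a factor controlled by $F$. This proves the estimate.
\end{proof}

\section{Existence of smooth standing waves}

\subsection{One step of the Newton scheme}

For $\lambda\ge1$ we define smoothing operators $\Pi_\lambda$ on pairs $(w,W)$ with $W$ supported in $\T^2\times{\rm supp}\,\chi$. On $w$, we use the spectral projection of $1+r^2-\partial_r^2-\Delta_X-\partial_\theta^2$ onto $[0,\lambda^2]$. On $W$, we cut off the frequencies larger than $\lambda$, and then multiply by a fixed smooth function of $u$ which is supported in $J$ and equals $1$ on ${\rm supp}\,\chi$. For $n,l\ge0$,
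$$\|\Pi_\lambda\xi\|_{n+l}\le C_{n,l}\lambda^l\|\xi\|_n,\qquad \|\xi-\Pi_\lambda\xi\|_n\le C_{n,l}\lambda^{-l}\|\xi\|_{n+l}.$$

\begin{lem}\label{newton}
There are $D$, $\delta_0>0$ and, for $\|y\|_D\le\delta_0$, a pair $\xi(y)=(w,W)$ as above, such that:
\begin{itemize}
\item[$(i)$] $\|E(y)\|_n+\|\xi(y)\|_n\le C_n(1+\|y\|_{n+D})$ for all $n$;
\item[$(ii)$] $\|\xi(y)\|_0\le C\|E(y)\|_D$;
\item[$(iii)$] if $\|E(y)\|_D\le\delta_0$, then for all $\lambda\ge1$,
$$\|E(y+\Pi_\lambda\xi(y))\|_0\le C\|E(y)\|_D^2+C\|\xi(y)-\Pi_\lambda\xi(y)\|_D.$$
\end{itemize}
\end{lem}

\begin{proof}
Apply Proposition~\ref{control} with $b_k=i|k|^{-1}\widehat{\ip Eh}_k(\theta_k)$. Since $\ip{W_u}h=\partial_e\cI W$, the function $F=-E-W_u$ satisfies the assumption of Proposition~\ref{linear}, which provides $w$. Statement $(i)$ holds because all the maps involved are tame. Their linearity shows that any fixed norm of $F$ and of $\xi$ is at most $C\|E\|_D$, if $D$ is large enough. This gives $(ii)$, and also
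$$\|E+Lw+W_u\|_0\le C\|E\|_D^2.$$
The first two derivatives of $E$ are bounded from a fixed norm into $\|\cdot\|_0$. So $(iii)$ follows from Taylor's formula.
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

{\it Step 1: The first approximation.} At $y=0$, condition \eqref{cond} says that $\widehat{(\cI V_1)}_k(\theta_k)=0$ for all $k\ne0$. Since $E(0)=0$, Proposition~\ref{linear} gives $v_1\in\cS$ with $Lv_1+(V_1)_u=0$. Hence $y_0=\eta(v_1,V_1)$ satisfies $\|E(y_0)\|_0\le C_1\eta^2$ for some $C_1>0$.

{\it Step 2: Iteration.} Set
$$\lambda_0=(C_1\eta^2)^{-1},\qquad\lambda_{i+1}=\lambda_i^{3/2},\qquad y_{i+1}=y_i+\Pi_{\lambda_i}\xi(y_i).$$
We prove by induction that, for small $\eta$,
\begin{equation}\label{induction}
\|y_i\|_D\le\delta_0,\qquad\|E(y_i)\|_0\le\lambda_i^{-1}.
\end{equation}
Assume this up to rank $i$. The constants below do not depend on $i$ or $\eta$. By Lemma~\ref{newton}~$(i)$, for $n\ge D$ and $l<i$,
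$$1+\|y_{l+1}\|_n\le C_n\lambda_l^D(1+\|y_l\|_n).$$
Since $\lambda_0\cdots\lambda_{i-1}\le\lambda_i^2$, this gives $1+\|y_i\|_n\le C_n^{i+1}\lambda_i^{2D}\le C_n'\lambda_i^{3D}$. So $E(y_i)$ and $\xi(y_i)$ are $O(\lambda_i^{3D})$ in every norm. Interpolating between $\|\cdot\|_0$ and a sufficiently high norm, first for $E$ and then, using $(ii)$, for $\xi$, we get
$$\|E(y_i)\|_n\le C_n\lambda_i^{-7/8},\qquad\|\xi(y_i)\|_n\le C_n\lambda_i^{-2/3}\qquad\hbox{for all }n.$$
By $(iii)$,
$$\|E(y_{i+1})\|_0\le C\lambda_i^{-7/4}+C\lambda_i^{-2}\|\xi(y_i)\|_{D+2}\le\lambda_{i+1}^{-1}$$
if $\eta$ is small. Moreover $\|y_{i+1}-y_0\|_n\le C_n\sum_l\lambda_l^{-2/3}\le C_n\eta^{4/3}$. This proves \eqref{induction}. It also shows that $y_i$ converges in every norm to some $y=y_0+O(\eta^{4/3})$ with $E(y)=0$.

{\it Step 3: Monotonicity.} Choose $r_0$ such that, for small $\eta$, $\partial_uf(X+re,U)<0$ when $|r|\ge r_0$. For small $\eta$ we also have $h>0$ when $|r|\le r_0$. Now $Lh=0$ and $h\in\cS$, so $h$ cannot have a negative minimum. The strong maximum principle, applied to $(r,\ell)\mapsto h(\theta,r,X+\ell\tau)$, then gives $h>0$. Thus $\partial_s\Phi<0$.

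{\it Step 4: Necessity.} If $E(y)=0$, then \eqref{energy} gives $\hat\cE_k(\theta_k)=0$ for all $k\ne0$. The first variation of $\int\frac12(\partial_rU)^2+P_0(U)\,dr$ at $U_0$ is zero. So under the assumptions of the converse statement,
$$\cE={\rm const}-\eta\int_\R V_1(X+re,U_0(r))\,dr+o(\eta).$$
Dividing $\hat\cE_k(\theta_k)$ by $\eta$ and letting $\eta\to0$ yields \eqref{cond}. \qed

\section{Motion by curvature}

In this section $y$ is the solution constructed above, so that $E=0$. We fix $\beta,\gamma>0$ such that $h_0-\beta f_0'(U_0)\ge2\gamma$ on $\R$. This is possible with $\beta$ small, because $h_0>0$ and $f_0'(U_0)$ has negative limits at $\pm\infty$. Let
$$z_0=M^{-1}h,\qquad c_0=c(z_0).$$
At $y=0$ one has $z_0=-h_0/\ip{h_0}{h_0}$ and $c_0=1$. We can therefore fix $\eta$ so small that
\begin{equation}\label{small}
h-2\dot j-\beta\,\partial_uf(X+re,U)\ge\gamma,\qquad \tfrac12\le c_0\le2.
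\end{equation}
From now on, constants may depend on this medium.

\subsection{Correctors}

\begin{lem}\label{corrector}
We have $\omega=\sigma+\sigma''$ and $\overline{c_0}=1/\mu$. In particular, $\mu$ is smooth and positive. For every $R\ge1$ there are $\Psi_R\in\cS$ and a smooth function $c_R(\theta,X)\in[\frac12,2]$ such that
$$h=L\Psi_R+Nc_R,\qquad |\dot c_R|+|\ddot c_R|\le CR^{-1/2}.$$
Moreover, $\max_X|c_R(\cdot,X)-1/\mu|\to0$ in $L^1(\Sp^1)$ as $R\to\infty$.
\end{lem}

\begin{proof}
By \eqref{omega} and Lemma~\ref{division}, $\omega$ depends only on $\theta$. Write $\oint p$ for the mean in $X$ of $\int p\,dr$. For $p\in\cS$ we have $\oint Tp=0$, $\oint rTp=\oint p$ and $\oint\Omega p=\partial_\theta\oint p$. Also $\sigma=\oint\mathfrak e$ and $m=\oint h^2$.

Multiplying the first identity in \eqref{energy} by $r$ gives $\sigma=-\oint h\,\partial_rU$. By \eqref{comm},
$$Ej=\partial_r(j\,\partial_rU)+\partial_\tau(j\dot U)-\Omega\mathfrak e-h\dot U,$$
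so $\sigma'=-\oint h\dot U$. Differentiating once more and using $\Omega h=Tj$, we get
$$\sigma''=\oint\big(j\dot h-h\dot j+h\,\partial_eU\big).$$
Hence $\sigma+\sigma''=\omega$. The mean of \eqref{reduced} with $F=h$ gives $\omega\overline{c_0}=m$.

Now use the heat semigroup along the direction $\tau$, and set
$$c_R=e^{R\partial_\tau^2}c_0,\qquad a_R=\int_0^Re^{s\partial_\tau^2}c_0\,ds,\qquad\Psi_R=z_0-a_Rh+\dot a_Rj.$$
Then $\ddot a_R=c_R-c_0$. So \eqref{ansatz} and $Lz_0=h-Nc_0$ give $L\Psi_R=h-Nc_R$. The bounds on $c_R$ and its derivatives follow from \eqref{small} and the heat kernel. Finally,
$$|c_R-\overline{c_0}|\le\sum_{k\ne0}|\widehat{(c_0)}_k(\theta)|\,e^{-R(k\cdot\tau)^2}.$$
The right-hand side is bounded, and tends to $0$ when the direction $\theta$ is irrational.
\end{proof}

\subsection{Construction of supersolutions}

Let $\Gamma_t$ be a smooth family of embedded arcs or closed curves, with outward normal $e(\theta)$, curvature $\kappa$ and normal velocity $\nu$. We work in a compact part of a tubular neighborhood of $\Gamma_t$. There we write $x=p+\varrho e$ with $p\in\Gamma_t$, and we assume that $|\kappa\varrho|\le\frac12$. The quantities $\theta$, $\kappa$ and $\nu$ are evaluated at $p$. Functions of $(\theta,r,X)$ are evaluated at $r=\varrho/\eps$ and $X=p/\eps$, so that $X+re=x/\eps$. Define
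$$q=\kappa+\nu c_R,\qquad \bar u=U+\eps\,(\nu\Psi_R+\beta q).$$

\begin{lem}\label{barrier}
There is $C_0$, independent of $R$ and of the curves, with the following property. Assume that for some $\delta>0$,
\begin{equation}\label{strict}
\kappa+\nu c_R(\theta,X)\ge\delta+C_0R^{-1/2}|\nu|\quad\hbox{on }\Gamma_t,\ \hbox{ for all }X\in\T^2.
\end{equation}
Then for small $\eps$, the function $\bar u$ is a supersolution of the equation in \eqref{scaled}, and $\bar u\ge\eps\beta\delta/2$. For any fixed $\varrho_0>0$, we have $\bar u\ge1$ in $\{\varrho\le-\varrho_0\}$ for small $\eps$, and $\bar u\to0$ uniformly in $\{\varrho\ge\varrho_0\}$.
\end{lem}

\begin{proof}
If $\ell$ denotes arclength on $\Gamma_t$, then
$$\Delta=\partial_\varrho^2+\frac\kappa{1+\kappa\varrho}\,\partial_\varrho+\Big(\frac1{1+\kappa\varrho}\,\partial_\ell\Big)^2.$$
On functions of $(\theta,r,X)$, we have $\partial_\varrho=\eps^{-1}\partial_r$ and $\partial_\ell=\eps^{-1}\partial_\tau+\kappa\partial_\theta$. At fixed $x$, $\partial_t\varrho=-\nu$ and $\partial_tp=\nu e+O(\varrho)$. Since the derivatives of $U$ decay rapidly in $r$, it follows that
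\begin{align*}
\eps^2\Delta U&=\partial_r^2U+\ddot U+\eps\kappa\big(\partial_r-\partial_e+2\partial_\tau\partial_\theta-2r\partial_\tau^2\big)U+O(\eps^2)\\
&=\partial_r^2U+\ddot U-\eps\kappa(h-2\dot j)+O(\eps^2),\\
\eps^2\partial_tU&=\eps\nu h+O(\eps^2).
\end{align*}
In the same way,
\begin{align*}
\eps^2(\partial_t-\Delta)(\nu\Psi_R)&=-\nu(\partial_r^2+\partial_\tau^2)\Psi_R+O(\eps),\\
\eps^2(\partial_t-\Delta)q&=-(1+\kappa\varrho)^{-2}\nu\ddot c_R+O(\eps).
\end{align*}
The error terms depend on $R$ and on the curves. Using $E=0$ and $h-L\Psi_R=Nc_R$, we obtain
$$\eps^2(\partial_t-\Delta)\bar u-f(x/\eps,\bar u)=\eps\Big[q\,(h-2\dot j-\beta\partial_uf)-\nu\dot c_Rj-\frac{\beta\nu\ddot c_R}{(1+\kappa\varrho)^2}\Big]+O(\eps^2).$$
By \eqref{small} and Lemma~\ref{corrector}, the bracket is at least $\gamma q-CR^{-1/2}|\nu|$. This is at least $\gamma\delta$ if $C_0$ is large.

For $|r|$ large we have $|\nu\Psi_R|\le\beta\delta/2$, and on bounded ranges of $r$ the function $U$ is bounded below by a positive constant. This gives $\bar u\ge\eps\beta\delta/2$. The last two assertions follow from the rapid decay of $U-U_0$ and $\Psi_R$.
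\end{proof}

Let $O$ be the open set of points of $(0,\infty)\times\R^2$ having a neighborhood on which $u^\eps\to0$ uniformly. Recall that $0\le u^\eps\le1$.

\begin{lem}\label{disc}
\begin{itemize}
\item[$(i)$] On compact subsets of $O$, we have $u^\eps=O(\eps^2)$.
\item[$(ii)$] If $t_1\ge0$ and $u^\eps(t_1,\cdot)=O(\eps^2)$ on $B_{2\rho}(x_1)$, then $u^\eps\to0$ uniformly on $[t_1,t_1+\rho^2/16]\times B_{\rho/2}(x_1)$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ Consider a cylinder $[t_1-\rho^2,t_1]\times\overline{B_\rho(x_1)}\subset O$. For small $\eps$ we have $f(x/\eps,u^\eps)\le-bu^\eps$ there, with $b=|f_0'(0)|/2$. By comparison,
$$u^\eps\le e^{-b(t-t_1+\rho^2)/\eps^2}+\rho^{-2}\big(|x-x_1|^2+4\eps^2/b\big).$$
It remains to evaluate this at $(t_1,x_1)$.

$(ii)$ Let $\Gamma_t$ be the circle with center $x_1$ and radius $\rho(t)=(\rho^2-8(t-t_1))^{1/2}$, with $e$ pointing to the center. Then $\kappa=-1/\rho(t)$, $\nu=4/\rho(t)$ and $q\ge1/\rho(t)$. So \eqref{strict} holds with $\delta=1/(2\rho)$ if $R$ is large. Lemma~\ref{barrier} applies in $\{|\varrho|\le\rho/4\}$.

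We extend $\bar u$ to the center as $\zeta\bar u+(1-\zeta)\eps\beta\delta$. Here $\zeta(\varrho)\in[0,1]$ is smooth, equals $1$ for $\varrho\le\rho/8$, and vanishes for $\varrho\ge\rho/4$. Where $\varrho\ge\rho/8$, the terms $U$ and $\Psi_R$ are smaller than any power of $\eps$, and the residual is
$$\eps\beta\Big[|f_0'(0)|\big(\zeta q+(1-\zeta)\delta\big)-\zeta(1+\kappa\varrho)^{-2}\nu\ddot c_R\Big]+O(\eps^2).$$
This is positive for large $R$ and small $\eps$. The extended function lies above $u^\eps$ on the parabolic boundary of $\{\varrho\ge-\rho/4,\ t_1\le t\le t_1+\rho^2/16\}$. The comparison principle gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}

We use the following facts about \eqref{levelset}, which hold for any continuous positive $\mu$; see \cite{cgg} and \cite[Chapters 2--4]{giga}.
\begin{itemize}
\item A continuous datum which is constant outside a ball has a unique solution $\phi$. On bounded time intervals, $\phi$ equals that constant for large $|x|$.
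\item If $\zeta$ is continuous and nondecreasing, then $\zeta(\phi)$ is also a solution.
\item In bounded cylinders, the comparison principle holds between semicontinuous subsolutions and supersolutions.
\item At points where the gradient of a test function vanishes, it is enough to consider test functions whose Hessian also vanishes. There the subsolution inequality says that the time derivative is nonpositive. This reduction is due to Barles and Georgelin \cite{bg}.
\end{itemize}
The general strategy is that of \cite{bs}. Let $A$ be the complement of $O$ in $(0,\infty)\times\R^2$. We show that the upper semicontinuous function $\mathbf 1_A$ is a subsolution of \eqref{levelset}. Let $\psi$ be smooth, and let $\mathbf 1_A-\psi$ have a local maximum at $(t_0,x_0)$. We may assume that $(t_0,x_0)\in A$, since $\mathbf 1_A$ is locally constant in $O$. Then $A\subset\{\psi\ge\psi(t_0,x_0)\}$ near this point.

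\smallskip
{\it Step 1: The case $\nabla\psi(t_0,x_0)\neq0$.} Let $e_0=e(\theta_0)$, $\kappa_0$ and $\nu_0$ be the outward normal, curvature and velocity of $\{\psi\ge\psi(t_0,x_0)\}$ at $(t_0,x_0)$. Suppose, for contradiction, that $\nu_0+\mu(\theta_0)\kappa_0>0$. Choose $\kappa_1<\kappa_0$ with $\kappa_1\neq0$ and $\nu_0+\mu(\theta_0)\kappa_1>0$.

Take the circular arc through $x_0$ with normal $e_0$ and curvature $\kappa_1$, and translate it by
\begin{equation}\label{translate}
\big(\nu_0(t-t_0)+K(t-t_0)^2\big)\,e_0.
\end{equation}
If $K$ is large, Taylor's formula shows that near $(t_0,x_0)$ the set $A\setminus\{(t_0,x_0)\}$ lies strictly on the inner side of this moving arc.

We now adapt the arc to the resonances. By Lemma~\ref{corrector}, there are smooth functions $c_R^\pm(\theta)\in[\frac14,4]$ with $c_R^-\le c_R\le c_R^+$, both converging to $1/\mu$ in $L^1$. Define
$$\kappa_R(\theta)=\kappa_1\,\mu(\theta)\,c_R^\pm(\theta),\qquad p_R(\theta)=x_0+\int_{\theta_0}^\theta\frac{\tau(\theta')}{\kappa_R(\theta')}\,d\theta',\qquad|\theta-\theta_0|\le\frac\pi4,$$
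where $\pm$ is the sign of $\kappa_1$. The arc $p_R$ has normal $e(\theta)$ and curvature $\kappa_R(\theta)$. These curvatures are bounded independently of $R$, and $p_R$ converges uniformly to the circular arc. For both signs, $\kappa_R\ge\kappa_1\mu c_R$.

Let $\Gamma_t$ be the arc $p_R$ translated by \eqref{translate} and by $-\varrho_1e_0$, where $\varrho_1>0$ is small. Its velocity is $\nu=(\nu_0+2K(t-t_0))\cos(\theta-\theta_0)$. We can choose a small closed cylinder $Q$ centered at $(t_0,x_0)$ and $\delta>0$, both independent of $R$ and of small $\varrho_1$, with two properties. First, $Q$ lies in a tubular neighborhood of $\Gamma_t$ where $|\kappa\varrho|\le\frac12$. Second, $\nu+\kappa_1\mu\ge4\delta$ at the corresponding points of $\Gamma_t$. At these points
$$\kappa_R+\nu c_R\ge(\kappa_1\mu+\nu)\,c_R\ge2\delta,$$
so \eqref{strict} holds for large $R$.

Fix $\varrho_1$ small and then $R$ large. There is then $\varrho_0>0$ such that $\varrho(t_0,x_0)>\varrho_0$, while $\varrho<-\varrho_0$ on the intersection of $A$ with the parabolic boundary of $Q$. On the part of this boundary where $\varrho\ge-\varrho_0$, Lemmas~\ref{barrier} and \ref{disc}~$(i)$ give $u^\eps\le C\eps^2\le\bar u$. On the remaining part, $u^\eps\le1\le\bar u$. Hence $u^\eps\le\bar u$ in $Q$. It follows that $u^\eps\to0$ uniformly near $(t_0,x_0)$, which contradicts $(t_0,x_0)\in A$.

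\smallskip
{\it Step 2: The case $\nabla\psi=0$ and $D^2\psi=0$ at $(t_0,x_0)$.} Suppose that $\partial_t\psi(t_0,x_0)>0$. By Taylor's formula, there is $b>0$ such that, for small $s>0$, the closed disc with center $x_0$ and radius $2\rho=bs^{1/3}$ lies in $O$ at time $t_0-s$. For small $s$ we have $\rho^2/16>2s$. Lemma~\ref{disc} then gives $(t_0,x_0)\in O$, again a contradiction.

\smallskip
{\it Step 3: Conclusion.} By Lemma~\ref{disc}~$(ii)$ with $t_1=0$, the closure of $A$ meets $\{t=0\}$ only in $\overline{A_0}$, and $A$ is bounded on bounded time intervals. Comparison gives $\mathbf 1_A\le\zeta(\phi)$ for every continuous nondecreasing $\zeta\ge0$ which equals $1$ on $[0,\infty)$. Hence $\{\phi<0,\ t>0\}\subset O$. Lemma~\ref{disc}~$(ii)$ also gives the convergence up to $t=0$.

The proof that $u^\eps\to1$ in $\{\phi>0\}$ is the same, with $0$ and $1$ exchanged and the inequalities reversed. Indeed, the computation in Lemma~\ref{barrier} shows that $\bar u$ is a subsolution when $q\le-\delta-C_0R^{-1/2}|\nu|$. \qed

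\end{document}
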